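\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{proposition}{Proposition}
\newtheorem*{restated}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Hidden Variables Are Nearly Free in Agnostic Density Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

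\begin{document}
\maketitle

\begin{abstract}
The classical theory of agnostic density estimation bounds sample complexity by the VC dimension of a family of sets attached to the model. Hidden variables break this theory: mixtures of just two densities from a class of constant dimension can have arbitrarily large dimension. For $k$-mixtures of a general class of dimension $d$, the known reduction uses $\tilde O(kd/\eps^4)$ samples. Even for Gaussian mixtures, the best approximation factor known at the near-optimal sample size is $6$.

We show that hidden variables cost only logarithmic factors in the sample size, and nothing in the approximation factor. For every class of pseudo-dimension $d$, its $k$-mixtures can be learned to total variation error $2\cdot\opt+\eps$ from $\tilde O(kd/\eps^2)$ samples. The factor $2$ is optimal, and the sample size is optimal up to logarithms. The same theorem covers hidden Markov models, Bayesian networks with discrete hidden nodes, and sum-product networks.

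Our proof lets sample points vote on the parameters. A recent theorem of Charikar, Ramakrishnan, and Wang says that every election has an approximately dominating committee of constant size, however many candidates there are. We use these committees to replace the model by a short list that fits the target almost as well as the whole model does.
\end{abstract}

\section{Introduction}

Many of the standard models in statistics explain data through variables that are never observed: the cluster behind a point, the states behind a time series, or the topics behind a document. These models are rarely exactly right. We would therefore like estimators that compete with the best density in the model, whatever distribution the data actually come from.

\begin{definition}[Agnostic learning]
For a class $\cH$ of densities and a target density $p$, let $\opt=\inf_{h\in\cH}\TV(p,h)$. An estimator \emph{learns $\cH$ with factor $\alpha$} if, for every $p$, it turns independent samples from $p$ into a density $\hat q$ such that $\TV(\hat q,p)\le\alpha\cdot\opt+\eps$ with probability at least $1-\delta$.
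\end{definition}

Finite classes are now well understood. Yatracos \cite{Yat85} obtained factor $3$ from $O(\log(|\cH|/\delta)/\eps^2)$ samples. Bousquet, Kane, and Moran \cite{BKM19} improved the factor to $2$, which is optimal \cite{CDSS14}, and later work recovered Yatracos' sample size \cite{BBEKM21,KST26}. For infinite classes, Yatracos' estimator achieves factor $3$ with $\log|\cH|$ replaced by the \emph{Yatracos dimension}, the VC dimension of the sets $\{x:h(x)>h'(x)\}$ \cite{DL01}. We will work with a parameter that is never larger.\footnote{In the notation of Definition \ref{def:pdim}, the points $u_i$ are necessarily distinct. If $f_A$ realizes the pattern $A$, then $f_A>f_{A^c}$ at exactly the points indexed by $A$.}

\begin{definition}[Pseudo-dimension]\label{def:pdim}
The \emph{pseudo-dimension} of a class $\cF$ of real functions is the largest $d$ for which there are pairs $(u_1,y_1),\dots,(u_d,y_d)$ such that $(\one[f(u_i)>y_i])_{i\le d}$ takes all $2^d$ values as $f$ ranges over $\cF$.
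\end{definition}

Unfortunately, neither parameter survives the introduction of hidden variables. Mixtures of two densities from a class of pseudo-dimension $4$ can have arbitrarily large pseudo-dimension (Appendix \ref{app:lower}). Even for mixtures of $k$ Gaussians in $\mathbb R^D$, the standard bound on the Yatracos dimension is $O(k^4D^4)$, against only $O(kD^2)$ parameters (see \cite{ABM18}).

Several works have found ways around this obstacle. Ashtiani, Ben-David, and Mehrabian \cite{ABM18} gave a general reduction that learns $k$-mixtures of a class of Yatracos dimension $d$ from $\tilde O(kd/\eps^4)$ samples. This leaves a gap of $\eps^{-2}$ to the lower bound, and it multiplies the approximation factor. Ashtiani, Ben-David, Harvey, Liaw, Mehrabian, and Plan \cite{ABHLMP20} closed the gap for Gaussian mixtures, showing that the sample complexity is $\tilde\Theta(kD^2/\eps^2)$. Their factor was later improved to $6$ \cite{BBEKM21}. Their method needs a compression scheme for the components, which they build from the geometry of Gaussians. Lecestre \cite{Lec23} handled mixtures of general classes of finite pseudo-dimension in Hellinger distance. That gives the right sample size when $\opt=0$, but in total variation it only gives error $O(\sqrt{\opt})+\eps$.

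This leaves the following question. It combines the gap in \cite{ABM18} with the problem, raised in \cite{BKM19}, of which infinite classes can be learned with factor $2$.

\begin{question}\label{q:main}
If a class has pseudo-dimension $d$, can its $k$-mixtures be learned agnostically from $\tilde O(kd/\eps^2)$ samples? Can the factor be $2$? More generally, what do hidden variables cost?
\end{question}

To address all three parts together, we use a definition that records how a density is assembled from local factors.

\begin{definition}[Latent models]\label{def:model}
Let $\cF$ be a class of functions $\cU\to[0,\infty)$, called \emph{parameters}. Let $\psi_1,\dots,\psi_N:\cX\to\cU$ be maps, called \emph{queries}, and let $\cZ\subseteq[N]^n$ with $n\le N$. Suppose that
\begin{equation}\label{eq:normal}
\sum_{z\in\cZ}\int\prod_{l=1}^n f_l(\psi_{z_l}(x))\,d\nu(x)=1\qquad\text{for all }f_1,\dots,f_n\in\cF,
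\end{equation}
where $\nu$ is the base measure on $\cX$. The associated \emph{latent model} consists of the densities
\[
h_f(x)=\sum_{z\in\cZ}\prod_{l=1}^n f(\psi_{z_l}(x)),\qquad f\in\cF.
\]
\end{definition}

One should picture a process that generates $x$ in $n$ random steps, where $z$ records the hidden choices and $f$ supplies the conditional density of each step. Condition \eqref{eq:normal} says that the process still makes sense if different steps use different parameters. The set $\cZ$ may be exponentially large in $N$.

\vspace{11pt}

We answer Question \ref{q:main} by showing that only the dimension of the \emph{parameters} matters.

\begin{theorem}\label{thm:main}
Every latent model with $N$ queries whose parameters have pseudo-dimension at most $d$ can be learned with factor $2$ from
\[
O\Big(\frac{d}{\eps^2}\,\log^3\frac{dN}{\eps\delta}\Big)\quad\text{samples.}
\]
\end{theorem}

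The table lists some consequences, which are verified in Section \ref{sec:prelims}. All of them hold with factor $2$. Here $\cG$ is any class of densities of pseudo-dimension $d$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
Model & Samples\\\hline
Mixtures of $k$ members of $\cG$ & $\tilde O(kd/\eps^2)$\\
Mixtures of $k$ Gaussians in $\mathbb R^D$ & $\tilde O(kD^2/\eps^2)$\\
Hidden Markov models with $k$ states and emissions in $\cG$ & $\tilde O((k^2+kd)/\eps^2)$\\
Sum-product networks with $e$ weights and $\ell$ leaves of dimension $d$ & $\tilde O((e+\ell d)/\eps^2)$
\end{tabular}
\end{center}

No separation, boundedness, identifiability, or mixing assumption is needed. For hidden Markov models, a sample is a trajectory, and its length enters only through the logarithm.

Theorem \ref{thm:main} leaves little room for improvement. The factor $2$ cannot be lowered in general, even for a class of two distributions \cite{CDSS14,BKM19}. The first two rows are tight up to logarithms, by Appendix \ref{app:lower} and \cite{ABHLMP20} respectively. Some structural assumption is also necessary. Bousquet, Kane, and Moran asked whether \emph{every} class that is learnable with some factor is learnable with factor $2$, and Appendix \ref{app:lower} gives a simple counterexample. Our guarantee is purely statistical, and we make no claim of computational efficiency.

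\subsection{Short Lists from Elections}

Since finite classes can be learned with factor $2$, it is natural to use part of the sample to reduce the model to a finite list. Compression schemes \cite{ABHLMP20} do this, but the list they produce is only guaranteed to contain a density within a constant multiple of $\opt$. That constant then multiplies the final factor. Our main technical result is a reduction with no such loss.

\begin{theorem}\label{thm:list}
Consider a latent model as in Theorem \ref{thm:main} with $\cF$ finite, and let $\Lambda=\ln\frac{dN}{\eps\delta}$. There is a deterministic procedure that takes $O(d\Lambda^2/\eps)$ samples and outputs a list $\cL\subseteq\cF$ with $\ln|\cL|=O(d\Lambda^3)$, such that the following holds. For every target $p$ and every $f\in\cF$, with probability at least $1-\delta$, some $g\in\cL$ satisfies
\[
\TV(p,h_g)\le\TV(p,h_f)+4\eps.
\]
\end{theorem}

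The bounds do not involve $|\cF|$, so a compactness argument will let us pass to infinite classes.

The obstacle in proving Theorem \ref{thm:list} is scale. The value of a parameter at a point can range over arbitrarily many orders of magnitude, as it does for Gaussians of unknown variance, so there is no fixed grid to round to. We find the right scale by holding elections. The candidates are the parameters, the voters are query points, and a voter $u$ prefers $g$ to $g'$ when $g(u)>g'(u)$. Only the \emph{order} of the values is used. The following result then applies.

\begin{fact}[Charikar, Ramakrishnan, and Wang \cite{CRW25}]\label{fact:crw}
Suppose finitely many voters each rank a finite set of candidates, and let $\gamma>0$. There is a set $S$ of $O(1/\gamma^2)$ candidates such that, for each candidate $a\notin S$, some $s\in S$ is preferred to $a$ by at least a $\frac12-\gamma$ fraction of the voters.
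\end{fact}

Their committee is a sample from a maximal lottery, a distribution over candidates that no single candidate beats on average. Each voter sees the candidates on a line, so the Dvoretzky--Kiefer--Wolfowitz inequality controls that voter's sampling error against all opponents at once. Averaging over the voters avoids any union bound over the candidates.

For us, Fact \ref{fact:crw} says that a constant-size committee, chosen without knowledge of $f$, has a member that is at least as large as $f$ at a constant fraction of the voters. Repeating the election among the remaining points produces an upper envelope for $f$. The envelope has small total mass, so it is rarely much larger than $f$ either. It therefore supplies the missing grid.

\subsection{Further Related Work}

\paragraph{Compression and lists.}
We borrow from \cite{ABHLMP20} the idea of enumerating all short descriptions made of sample points and a few extra bits. Aden-Ali and Ashtiani \cite{AA20} used that framework to learn tree-structured sum-product networks with Gaussian or discrete leaves. Theorem \ref{thm:main} allows arbitrary acyclic structure, general leaves, and misspecified targets. The relation between compression and list learning is developed in \cite{BBCKS23}. For binary classes, Moran and Yehudayoff \cite{MY16} obtained compression schemes by sampling from a minimax strategy.

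\paragraph{Robust estimation.}
We repeatedly compare a varying parameter with one fixed parameter, which produces a VC class. The same device is central to $\rho$-estimation \cite{BBS17}, on which \cite{Lec23} is based. Compton and Li \cite{CL26} study minimum-distance estimators for Gaussian mixtures in Hellinger distance. In one dimension, factors approaching $2$ were known for classes approximated by piecewise polynomials \cite{HJOR22}.

\paragraph{Committees.}
Fact \ref{fact:crw} was proved independently, by different methods, by Bourneuf, Charbit, and Thomass\'e \cite{BCT25}. The idea of running a new election among the voters who are not yet satisfied appears in the work of Jiang, Munagala, and Wang \cite{JMW20}.

\section{Preliminaries and Notation}\label{sec:prelims}

\paragraph{Densities.}
The measure $\nu$ is $\sigma$-finite, all maps are measurable, and all densities, including the target, are taken with respect to $\nu$. We omit $d\nu$ from integrals and use
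\[
\TV(p,q)=\int(p-q)_+=1-\int\min(p,q).
\]
Throughout, $d\ge1$, $\eps,\delta\in(0,\frac12]$, and $\Lambda=\ln\frac{dN}{\eps\delta}$. All implied constants are absolute.

\paragraph{VC theory.}
Let $\cF$ be finite with pseudo-dimension at most $d$. By the Sauer--Shelah lemma, on any $t$ pairs $(u_i,y_i)$ the comparisons $g(u_i)>y_i$ form at most $(t+1)^d$ patterns as $g$ ranges over $\cF$. The same holds with $\ge$ in place of $>$, by lowering each $y_i$ slightly. Likewise, for fixed $f$, the sets $\{u:g(u)\ge f(u)\}$ form a family of VC dimension at most $d$. We use two classical bounds \cite{VC71,BEHW89}.

\begin{fact}\label{fact:vc}
Let $\mathcal A$ be a finite family of events, and draw $t$ independent points.
\begin{enumerate}
\item[(a)] If $\mathcal A$ has VC dimension at most $d$ and $t\ge C_0d$, where $C_0$ is an absolute constant, then with probability at least $\frac34$ every event in $\mathcal A$ has empirical frequency within $\frac1{12}$ of its probability.
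\item[(b)] Suppose $\mathcal A$ has at most $\Pi$ traces on any $2t$ points, and $t\ge8/\eps$. The probability that some event of probability more than $\eps$ contains none of the points is at most $2\Pi\cdot2^{-\eps t/2}$.
\end{enumerate}
\end{fact}

\paragraph{Committees.}
Fix an ordering of the finite class $\cF$ for breaking ties. Given $u_1,\dots,u_t\in\cU$, let voter $i$ rank the members of $\cF$ by their values at $u_i$. Fact \ref{fact:crw} with $\gamma=\frac16$ gives a committee $S\subseteq\cF$ of size at most an absolute constant $c_0$ such that
\begin{equation}\label{eq:committee}
\text{for every }f\in\cF,\text{ some }s\in S\text{ has }s(u_i)\ge f(u_i)\text{ for at least }t/3\text{ indices }i.
\end{equation}
(If $f\in S$, take $s=f$.) We write $S(u_1,\dots,u_t)$ for the first such committee in a fixed order.

\paragraph{Selection.}
The next lemma is due to Kale, Shaeiri, and Talwar \cite{KST26} for countable domains, and to \cite{BBEKM21} up to logarithmic factors. Appendix \ref{app:select} gives a proof for general measure spaces.

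\begin{lemma}\label{lem:select}
Given densities $h_1,\dots,h_M$ and $T$ samples from $p$, a deterministic procedure outputs a density $q$ such that, with probability at least $1-\delta$,
\[
\TV(q,p)\le2\min_i\TV(p,h_i)+3\sqrt{\ln(M/\delta)/T}.
\]
\end{lemma}

\paragraph{Examples.}
If $\cU$ is a disjoint union and $f$ is chosen from a separate class on each part, the pseudo-dimension is at most the sum over the parts. Probability vectors on $k$ points have pseudo-dimension at most $k$.

For a \emph{mixture}, $f$ consists of a weight vector $w$ and components $g_1,\dots,g_k\in\cG$, so the pseudo-dimension is at most $k+kd$. There are $2k$ queries, returning $w_i$ and $g_i(x)$, and $n=2$. Gaussian log-densities lie in a vector space of dimension $\binom{D+2}{2}$, which bounds their pseudo-dimension.

For a \emph{Bayesian network} whose hidden nodes take finitely many values, $f$ lists the conditional densities, which may be shared between nodes. There is one query for each node and each assignment to the hidden variables among that node and its parents. Condition \eqref{eq:normal} holds because any choice of conditional densities defines a distribution. A hidden Markov model of length $T$ is the special case with pseudo-dimension at most $k+k^2+kd$ and $N=O(k^2T)$.

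A complete and decomposable \emph{sum-product network} generates $x$ by a depth-first traversal. The traversal picks one child of each sum node, visits every child of each product node, and draws a block of coordinates at each leaf. We use one query for each weight, one for each leaf, and a dummy query at which every parameter equals $1$. The sequence $z$ lists the weights and leaves encountered, padded with the dummy query. Changing parameters between steps still generates a distribution, so \eqref{eq:normal} holds.

\section{Proof of Theorem \ref{thm:main}}

We begin with the reason no factor is lost. It would be hopeless to look for $g$ with $h_g$ close to $h_f$, because $h_f$ can put mass where $p$ never produces a sample. But that mass contributes nothing to $\TV(p,h_f)=1-\int\min(p,h_f)$. All we need is for $h_g$ to be almost as large as $h_f$ on the \emph{overlap} $\min(p,h_f)$.

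This one-sided goal has two advantages. It passes through sums and products, so it can be checked one factor at a time. And the overlap lies below both densities. Since it lies below $p$, the sample contains points drawn from it, and these will be our voters. Since it lies below $h_f$, it has little mass where a factor of $h_f$ is tiny.

Until the last step of the section, $\cF$ is finite. Fix $p$ and $f\in\cF$. For $(x,z)\in\cX\times\cZ$, write $u_l=\psi_{z_l}(x)$, and define
\[
\theta(x,z)=\prod_{l=1}^nf(u_l),\qquad
\mu(x,z)=\theta(x,z)\cdot\min\Big(1,\frac{p(x)}{h_f(x)}\Big),
\]
with $\mu(x,z)=0$ when $h_f(x)=0$. We also regard $\mu$ as a measure on $\cX\times\cZ$. By construction,
\begin{equation}\label{eq:overlap}
\mu\le\theta\qquad\text{and}\qquad\sum_z\mu(x,z)=\min(p(x),h_f(x)).
\end{equation}
In particular, $\mu$ has total mass $1-\TV(p,h_f)$. The objects $f$ and $\mu$ appear only in the analysis, and our procedures never use them.

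\begin{lemma}[Envelopes]\label{lem:envelope}
For some $R=O(\Lambda^2)$, there is a deterministic procedure that takes $O(d\Lambda^2/\eps)$ samples and outputs $\exp(O(d\Lambda^3))$ functions on $\cU$, each the pointwise maximum of at most $R$ members of $\cF$. With probability at least $1-\delta/2$, one of these functions $\rho$ satisfies
\begin{equation}\label{eq:upper}
\mu\{(x,z):f(u_l)>\rho(u_l)\text{ for some }l\}\le\eps.
\end{equation}
\end{lemma}

\begin{proof}
Set
\[
\lambda=\ln(1+n),\qquad R_0=\lceil8\lambda\ln(2\lambda/\eps)\rceil,\qquad R=4R_0+\lceil8\ln(2/\delta)\rceil,
\]
and let $t=\lceil C_0d\rceil$ and $m_0=\lceil8t/\eps\rceil$. Split the sample into $R$ blocks of size $m_0$.

Start from the empty maximum $\rho=0$, and process the blocks in order. For each block, we may either leave $\rho$ unchanged or make the following update. Choose $t$ voters $v_1,\dots,v_t$, each of the form $\psi_a(X)$ with $a\in[N]$ and $X$ in the block. Then choose $s\in S(v_1,\dots,v_t)$ and replace $\rho$ by $\max(\rho,s)$. The procedure outputs the results of \emph{all} sequences of choices. Their number is at most
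\[
\big(1+c_0(m_0N)^t\big)^R=\exp(O(d\Lambda^3)).
\]
It remains to exhibit one good sequence. In doing so, we may use $p$, $f$, and extra randomness.

Call position $l$ of $(x,z)$ \emph{uncovered} if $f(u_l)>\rho(u_l)$, and let $c(x,z)$ count the uncovered positions. Define
\[
\beta=\mu\{c\ge1\},\qquad\Phi=\int\ln(1+c)\,d\mu.
\]
Neither quantity increases when $\rho$ is updated, and
\begin{equation}\label{eq:potential}
\beta\ln2\le\Phi\le\beta\lambda.
\end{equation}
Suppose that $\beta>\eps$ at the start of a block. We claim that, conditional on the past, with probability at least $\frac12$ some update multiplies $\Phi$ by at most $1-\frac1{8\lambda}$.

For each $X$ in the block, independently, attach the label $z$ with probability $\mu(X,z)/p(X)$, and discard $X$ with the remaining probability. This is possible by \eqref{eq:overlap}. Keep $(X,z)$ only if $c(X,z)\ge1$. In that case, pick a uniformly random uncovered position $l$ and produce the voter $\psi_{z_l}(X)$.

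Each sample point produces a voter with probability $\beta$. The voters are independent with a common law $\pi$, obtained by drawing $(x,z)$ from $\mu$ conditioned on $c\ge1$ and then choosing a uniformly random uncovered position. The number of voters is binomial with mean at least $8t$, so by Chebyshev's inequality it is at least $t$ with probability at least $\frac34$.

Take the first $t$ voters. Apply Fact \ref{fact:vc}(a) to the sets $\{u:s(u)\ge f(u)\}$ for $s\in\cF$. With probability at least $\frac12$ in total, there are enough voters and all of these sets have frequency within $\frac1{12}$ of their $\pi$-measure. In that event, \eqref{eq:committee} provides a committee member $s$ with
\[
\pi\{u:s(u)\ge f(u)\}\ge\tfrac13-\tfrac1{12}=\tfrac14.
\]
Let $\Delta(x,z)$ be the number of positions that become covered when $\rho$ is replaced by $\max(\rho,s)$. The last display says that $\int_{c\ge1}(\Delta/c)\,d\mu\ge\beta/4$. Whenever $c\ge1$,
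\[
\ln(1+c)-\ln(1+c-\Delta)\ge\frac{\Delta}{1+c}\ge\frac{\Delta}{2c}.
\]
Hence $\Phi$ decreases by at least $\beta/8$, which is at least $\Phi/(8\lambda)$ by \eqref{eq:potential}. This proves the claim.

Call a block \emph{successful} if it starts with $\beta\le\eps$, or if we find the update in the claim. We make that update when we find it, and otherwise leave $\rho$ unchanged. Each block succeeds with conditional probability at least $\frac12$. By Hoeffding's inequality, at least $R/4\ge R_0$ blocks succeed, except with probability $e^{-R/8}\le\delta/2$. In that case, either $\beta\le\eps$ was reached along the way, or at the end
\[
\Phi\le\lambda e^{-R_0/(8\lambda)}\le\eps/2,
\]
and $\beta\le\eps$ follows from \eqref{eq:potential}.
\end{proof}

Next, we use the envelope as a unit of measurement for rounding.

\begin{proof}[Proof of Theorem \ref{thm:list}]
Run the procedure of Lemma \ref{lem:envelope}, and set
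\[
\kappa=\frac{\eps}{nR},\qquad\eta=\frac\eps n,\qquad J=\Big\lceil\frac{\ln(1/\kappa)}{\eta}\Big\rceil+1,
\]
so that $(1-\eta)^J<\kappa$. Draw fresh samples $X_1,\dots,X_{m_1}$, where $m_1=\lceil C_1d\Lambda/\eps\rceil$ for a large absolute constant $C_1$.

For each function $\rho$ produced by the lemma, define the \emph{$\rho$-pattern} of $g\in\cF$ to be the outcomes of the comparisons
\[
g(\psi_a(X_i))>(1-\eta)^j\rho(\psi_a(X_i)),\qquad i\in[m_1],\ a\in[N],\ j\in[J].
\]
For every $\rho$ and every $\rho$-pattern that occurs, put the first parameter with that pattern into $\cL$. Each $\rho$ contributes at most $(m_1NJ+1)^d=\exp(O(d\Lambda))$ parameters, so $\ln|\cL|=O(d\Lambda^3)$.

Condition on the samples used by the lemma, and suppose one of its outputs satisfies \eqref{eq:upper}. Fix such a $\rho$. Let $g\in\cL$ be the representative of the $\rho$-pattern of $f$. We show in three steps that $g$ is as required.

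\medskip\noindent\emph{The envelope is rarely too large.}
Write $\rho=\max_{s\in W}s$ with $W\subseteq\cF$ and $|W|\le R$. Fix a position $l$. On the set where $f(u_l)<\kappa\rho(u_l)$, we have
\[
\mu(x,z)\le\theta(x,z)\le\kappa\sum_{s\in W}s(u_l)\prod_{l'\ne l}f(u_{l'}).
\]
By \eqref{eq:normal}, each term of the sum has total mass $1$. Summing over the $n$ positions gives
\begin{equation}\label{eq:lower}
\mu\{(x,z):f(u_l)<\kappa\rho(u_l)\text{ for some }l\}\le n\kappa R=\eps.
\end{equation}

\medskip\noindent\emph{Rounding is accurate within the range of the envelope.}
Say that $u\in\cU$ is \emph{in range} if $\kappa\rho(u)\le f(u)\le\rho(u)$. For $g'\in\cF$, let $E_{g'}$ be the set of $x$ such that, for some $a\in[N]$, the point $u=\psi_a(x)$ is in range and $g'(u)<(1-\eta)f(u)$.

We check that $E_g$ contains none of $X_1,\dots,X_{m_1}$. Suppose $u=\psi_a(X_i)$ is in range. We may assume $f(u)>0$, and then $\rho(u)>0$ as well. Since $(1-\eta)^J<\kappa$, there is $j\in[J]$ with
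\[
(1-\eta)^j\rho(u)<f(u)\le(1-\eta)^{j-1}\rho(u).
\]
As $g$ and $f$ have the same pattern, $g(u)>(1-\eta)^j\rho(u)\ge(1-\eta)f(u)$.

The family $\{E_{g'}:g'\in\cF\}$ does not depend on the fresh samples. Its trace on $2m_1$ points is determined by comparing $g'$ with $(1-\eta)f$ at $2m_1N$ query points, so there are at most $(2m_1N+1)^d$ traces. For $C_1$ large enough, Fact \ref{fact:vc}(b) shows that $\int_{E_g}p\le\eps$ with probability at least $1-\delta/2$. By \eqref{eq:overlap}, this gives
\begin{equation}\label{eq:round}
\mu\{(x,z):x\in E_g\}\le\eps.
\end{equation}

\medskip\noindent\emph{The overlap is preserved.}
Let $G$ be the set of pairs $(x,z)$ outside the three sets in \eqref{eq:upper}, \eqref{eq:lower}, and \eqref{eq:round}. Then $\mu(G)\ge1-\TV(p,h_f)-3\eps$. For $(x,z)\in G$, every $u_l$ is in range and $x\notin E_g$, so
\[
\prod_{l=1}^ng(u_l)\ge(1-\eta)^n\,\theta(x,z)\ge(1-\eps)\,\mu(x,z).
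\]
Thus $h_g(x)\ge(1-\eps)\sum_{z:(x,z)\in G}\mu(x,z)$. By \eqref{eq:overlap}, $p(x)$ is also at least this large. Therefore
\[
1-\TV(p,h_g)=\int\min(p,h_g)\ge(1-\eps)\mu(G)\ge1-\TV(p,h_f)-4\eps.
\]
The total failure probability is at most $\delta$.
\end{proof}

We can now prove the main theorem, which we restate in full.

\begin{restated}
For every latent model with $N$ queries and parameters of pseudo-dimension at most $d$, there is a deterministic estimator $\hat q$ using $m=O(d\Lambda^3/\eps^2)$ samples such that, for every density $p$, with probability at least $1-\delta$,
\[
\TV(\hat q,p)\le2\inf_{f\in\cF}\TV(p,h_f)+\eps.
\]
\end{restated}

\begin{proof}
First let $\cF'\subseteq\cF$ be finite. Apply Theorem \ref{thm:list} to $\cF'$, and then apply Lemma \ref{lem:select} to the list, using fresh samples. In both steps, use failure probability $\delta\eps/2$, which changes $\Lambda$ only by a constant factor.

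We obtain an estimator $q_{\cF'}$ whose sample size $m=O(d\Lambda^3/\eps^2)$ does not depend on $\cF'$. For every $p$ and $f\in\cF'$, it satisfies $\TV(q_{\cF'},p)\le2\TV(p,h_f)+9\eps$ with probability at least $1-\delta\eps$.

View an estimator as a function $q(\mathbf x,x)$ of the sample $\mathbf x\in\cX^m$ and the point $x\in\cX$. For any such $q\ge0$, define
\[
L_{p,f}(q)=\E_{\mathbf x\sim p^m}\Big[\Big(\int\big(p-q(\mathbf x,\cdot)\big)_+-2\TV(p,h_f)-9\eps\Big)_+\Big].
\]
The quantity inside the expectation is at most $1$, so $L_{p,f}(q_{\cF'})\le\delta\eps$ whenever $f\in\cF'$. We now take a limit over $\cF'$.

By rescaling all densities, we may assume for this step that $\nu$ is a probability measure. For an integer $K\ge1$, let $\mathcal C_K\subseteq L^2(\nu^{m+1})$ consist of the functions with $0\le q\le K$ and $\int q(\mathbf x,\cdot)\le1$ for almost every $\mathbf x$. This set is bounded, closed, and convex, and hence weakly compact. The functional $L_{p,f}$ is convex, and it is norm-continuous on $\mathcal C_K$ by dominated convergence. Its sublevel sets in $\mathcal C_K$ are therefore weakly closed. It is also nonincreasing in $q$, and
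\[
L_{p,f}(\min(q,K))\le L_{p,f}(q)+\int(p-K)_+.
\]

Choose an ultrafilter on the nonempty finite subsets of $\cF$ that contains $\{\cF':f\in\cF'\}$ for every $f$. Let $q^{(K)}\in\mathcal C_K$ be the weak limit of $\min(q_{\cF'},K)$ along it. Then $q^{(K)}\le q^{(K+1)}$ almost everywhere, and for all $p$ and $f$,
\[
L_{p,f}(q^{(K)})\le\delta\eps+\int(p-K)_+.
\]
Put $q=\sup_Kq^{(K)}$. By monotone convergence, $q(\mathbf x,\cdot)$ has mass at most $1$ for almost every $\mathbf x$. Add a constant to it to obtain a density $\hat q(\mathbf x,\cdot)$, and define $\hat q$ arbitrarily on the null set of remaining samples. Since $\hat q\ge q^{(K)}$ for every $K$, we get $L_{p,f}(\hat q)\le\delta\eps$ for all $p$ and $f$.

Finally, given $p$, choose $f$ with $\TV(p,h_f)\le\opt+\eps$. By Markov's inequality, $\TV(\hat q,p)\le2\cdot\opt+12\eps$ with probability at least $1-\delta$. Replacing $\eps$ by $\eps/12$ completes the proof.
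\end{proof}

\begin{remark}
The list in Theorem \ref{thm:list} consists of members of the model. For finite $\cF$, any selection procedure can therefore be run on it with no loss in that procedure's factor. For example, Yatracos' estimator returns a member of the model with factor $3$, again from $O(d\Lambda^3/\eps^2)$ samples. For infinite $\cF$, our limiting argument is nonconstructive and gives only an improper estimator.
\end{remark}

\section{Discussion}

Hidden variables can make the dimension of a model explode, yet Theorem \ref{thm:main} shows that they barely affect how well it can be learned. The proof never compares two marginal densities until the list is already short. Before that point it works with individual factors, and it locates their scale by majority votes. We close with two questions.

\paragraph{The logarithms.}
We have not tried to optimize the factor $\Lambda^3$. Appendix \ref{app:lower} shows that a factor of $\log N$ is needed already when $d=1$. What is the exact worst-case sample complexity as a function of $d$, $N$, and $\eps$?

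\paragraph{Continuous hidden variables.}
The same example shows that Theorem \ref{thm:main} cannot extend to arbitrary hidden variables with infinitely many values. It would be interesting to find a natural condition, perhaps a dimension of the hidden variable itself, that could take the place of $\log N$.

\appendix

\section{A note on lower bounds}\label{app:lower}

\paragraph{The sample size.}
Split $kd\ge2$ points into $k$ blocks of size $d$, and let $\cG$ consist of the distributions supported within a single block. In a shattered set, all thresholds are nonnegative, and the all-ones pattern forces the points into one block. So $\cG$ has pseudo-dimension at most $d$. Its $k$-mixtures are all the distributions on $kd$ points, and learning these takes $\Omega(kd/\eps^2)$ samples.

For the dependence on $N$, take any densities $g_1,\dots,g_N$. Let $n=1$, $\cZ=[N]$, $\psi_a(x)=(a,x)$, and $f_i(a,x)=\one[a=i]\,g_i(x)$. These parameters have disjoint supports, so their pseudo-dimension is at most $1$. The latent model is $\{g_1,\dots,g_N\}$, which can require $\Omega(\log N/\eps^2)$ samples (see \cite{AACS26}).

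\paragraph{Mixtures can have unbounded dimension.}
Let $A_1,\dots,A_M$ be all the subsets of $[t]$, and let $c=1/(t(2M+1))$. Define distributions on $[t]\cup\{*\}$ by
\[
g_i(x)=c\,(2i+\one[x\in A_i]),\qquad g_i'(x)=c\,(2M-2i)\qquad(x\in[t]),
\]
with the remaining mass on $*$. On $[t]$, each of the two families is a chain in the pointwise order. Together they realize at most $2(r+1)$ patterns on $r$ pairs, so they shatter at most three points of $[t]$. Their union therefore has pseudo-dimension at most $4$. On the other hand, $\frac12(g_i+g_i')=c\,(M+\frac12\one_{A_i})$ on $[t]$, so mixtures of two members shatter all of $[t]$.

\paragraph{Learnability alone does not give factor two.}
The following example answers the general question of \cite{BKM19} in the negative. The device of labeling each distribution by an atom also appears in \cite{BBKL23}.

\begin{proposition}
There is a class of distributions on a countable set that can be learned with factor $6$ from $O(\log(1/\delta)/\eps^2)$ samples, but cannot be learned with any factor $\alpha<3$ from any finite number of samples.
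\end{proposition}

\begin{proof}
The domain consists of the positive integers, together with one label $\langle A\rangle$ for each finite nonempty set $A$ of them. Let $h_A$ put mass $\frac13$ on $\langle A\rangle$ and spread the rest uniformly over $A$.

By the Dvoretzky--Kiefer--Wolfowitz inequality, $O(\log(1/\delta)/\eps^2)$ samples estimate all point masses within $\eps/6$, with probability at least $1-\delta$. Output $h_A$ for the most frequent label, breaking ties arbitrarily. If $\opt\ge(1-\eps)/6$, any output satisfies the guarantee. Otherwise $\TV(p,h_A)<(1-\eps)/6$ for some $A$. Then $\langle A\rangle$ has mass more than $(1+\eps)/6$, and every other label has mass less than $(1-\eps)/6$. So we output $h_A$. Every other member is at distance more than $\frac16$ from $p$, so our error is $\opt$.

For the lower bound, let $A$ be a uniformly random $M$-element subset of $[M^2]$, and let $p$ be uniform on $A$. Then $\opt\le\frac13$. Given $m<M$ samples, each unseen point lies in $A$ with conditional probability at most $M/(M^2-m)$. Hence any estimator $q$ has
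\[
\E\sum_x\min(p(x),q(x))\le\frac mM+\frac{M}{M^2-m}.
\]
For fixed $m$, this tends to $0$ as $M$ grows, so $\TV(q,p)$ tends to $1$ in probability. This contradicts the guarantee whenever $\alpha/3+\eps<1$.
\end{proof}

\section{Selection from a finite list}\label{app:select}

We prove Lemma \ref{lem:select} for completeness and claim no novelty for it. As in \cite{KST26}, we run multiplicative weights with one sample per round. Weighted medians of the hypotheses are used in \cite{Zou26}, and the picture of a lottery as a row of segments follows \cite{CRW25}.

\begin{proof}[Proof of Lemma \ref{lem:select}]
Let $w$ be a distribution on $[M]$ with full support. For each $x$, tile $[0,1]$ by segments of lengths $w_i$, in increasing order of $h_i(x)$, breaking ties by index. For $r\in[0,1]$, let $q_r^-(x)$ and $q_r^+(x)$ be the values $h_i(x)$ of the segments immediately to the left and to the right of $r$. At the endpoints, set $q_0^-=q_0^+$ and $q_1^+=q_1^-$.

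The mass $\int q_r^+$ is nondecreasing and right-continuous in $r$. It is at most $1$ at $r=0$ and at least $1$ at $r=1$. At the least $r$ with $\int q_r^+\ge1$, we have $\int q_r^-\le1$. So some convex combination $q$ of $q_r^-$ and $q_r^+$ is a density.

Let $F_i(x)\in[0,1]$ be the fraction of segment $i$ that lies to the right of $r$. Then $\sum_iw_iF_i(x)=1-r$ for every $x$. Moreover, $F_i=1$ where $h_i>q$, and $F_i=0$ where $h_i<q$. It follows that
\begin{equation}\label{eq:test}
\TV(h_i,q)-\TV(h_i,p)\le\int F_i\,(h_i-q)-\int F_i\,(h_i-p)=\int F_i\,(p-q).
\end{equation}

In round $t=1,\dots,T$, apply this construction to the current weights $w^t$, obtaining $q^t$ and $F_i^t$. Draw $X_t\sim p$, and give index $i$ the gain
\[
G_i^t=F_i^t(X_t)-\int F_i^t\,q^t\in[-1,1].
\]
The weights are $w_i^t\propto\exp\big(\zeta\sum_{s<t}G_i^s\big)$, with $\zeta=\sqrt{2\ln M/T}$. Since $\sum_iw_i^tG_i^t=0$ in every round, the usual regret bound gives $\sum_tG_i^t\le\sqrt{2T\ln M}$ for all $i$.

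The conditional mean of $G_i^t$ is the right side of \eqref{eq:test}. By the Azuma--Hoeffding inequality and a union bound, with probability at least $1-\delta$, for all $i$,
\[
\sum_{t=1}^T\big(\TV(h_i,q^t)-\TV(h_i,p)\big)\le\sqrt{2T\ln M}+\sqrt{\tfrac12T\ln(M/\delta)}.
\]
Output $\bar q=\frac1T\sum_tq^t$. By convexity, $\TV(h_i,\bar q)\le\TV(h_i,p)+3\sqrt{\ln(M/\delta)/T}$ for all $i$, and the triangle inequality finishes the proof.
\end{proof}

\end{document}
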